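\documentclass[aps,prl,onecolumn,groupedaddress]{revtex4}

\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\prf}{\smallskip\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{A rigorous lower bound for the stiffness exponent of the
two-dimensional Ising spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the mean modulus of the domain wall energy of the
$L\times L$ Gaussian Ising spin glass is at least $cL^{-0.605}$, so
that $\theta\ge-0.605$. This improves the elementary bound
$\theta\ge-1$, and uses neither conformal invariance nor any droplet
model assumption. The exact value of $\theta$ remains open.
\end{abstract}

\maketitle

For the two-dimensional Ising spin glass~\cite{EA75} with Gaussian
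bonds, Amoruso {\it et al.}~\cite{AHHM06} were led by conformal
invariance to propose
\begin{equation}
  d_f = 1+\frac{3}{4(3+\theta)} \, .
  \label{eq:AHHM}
\end{equation}
Here $d_f$ is the fractal dimension of a domain wall, and the energy of
a wall of size $L$ is of order $L^\theta$. Fisch~\cite{Fis07} added the
assumption $d_f=1-\theta$, and conjectured
$\theta=(\sqrt6-3)/2\approx-0.2753$. Khoshbakht and Weigel~\cite{KW18}
have since measured $\theta=-0.2793(3)$ and $d_f=1.27319(9)$, which
disagree with both the conjecture and Eqn.~\ref{eq:AHHM}. Much less has
been proved. There is the upper bound $\theta\le1/2$~\cite{FH88,ANSW14},
and there are results on chaos and critical droplets~\cite{Cha23}. We
know of no published lower bound better than the elementary
$\theta\ge-1$, the value for a chain. The purpose of this note is to
improve that bound by an explicit power of $L$.

Let $H=-\sum J_{ij}\sigma_i\sigma_j$ on the $L\times L$ square lattice,
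with independent standard Gaussian bonds and free boundaries at the top
and bottom. Let $\Delta E_L$ be the difference between the ground state
energies with antiperiodic and periodic horizontal boundary conditions.
Define
\begin{equation}
  \kappa(\delta)=\frac{\Gamma(1-\delta)^2}{\Gamma(1-2\delta)}
  =\prod_{j\ge1}\Big[1-\frac{\delta^2}{(j-\delta)^2}\Big] \, .
  \label{eq:kappa}
\end{equation}
This function decreases from 1 to 0 on $[0,1/2]$. Let $\delta_0$ be the
solution of $\kappa(\delta_0)=1/2$.

\stmt{Theorem} {\it For each $0<\delta<\delta_0$ there is a constant
$C$ such that, for all $L\ge4$ and $t>0$,}
\begin{equation}
  \PP(|\Delta E_L|\le t)\le C\,t\,L^{1-\delta} \, .
  \label{eq:main}
\end{equation}

We first bound the density of $\Delta E_L$ at zero by a crossing
probability for minimum directed spanning trees (Lemmas 1--3). These
lemmas are tools, and are proved for completeness. The new step is a
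power-law bound on that probability (Lemmas 4--6). Its geometric
starting point, Lemma 4, adapts the crossing argument by which Zerner
and Merkl~\cite{ZM01} proved a zero-one law for planar walks in a random
environment. Ties between energies or weights have probability zero, and
are ignored throughout.

\medskip

The dual graph $G$ has as its vertices the plaquettes
$\mathbb{Z}_L\times\{1,\dots,L-1\}$, a vertex $a$ below the sample, and
a vertex $b$ above it. For a set $F$ of edges, let $\partial F$ be its
set of vertices of odd degree, and $J(F)=\sum_{e\in F}J_e$. Put
\[
  f(X)=\min\{J(F):\partial F=X\}\, ,\qquad
  D=f(\{a,b\})-f(\emptyset)\, .
\]
Up to a global flip, periodic spin configurations correspond to the sets
$F$ with $\partial F=\emptyset$, and antiperiodic ones to those with
$\partial F=\{a,b\}$. In both cases the energy is $2J(F)-\sum_eJ_e$.
Therefore $\Delta E_L=2D$. Reversing the signs of the bonds in a set
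$F_0$ preserves their law, and has the effect
\begin{equation}
  f(X)\ \longmapsto\ f(X\triangle\partial F_0)-J(F_0)\, .
  \label{eq:gauge}
\end{equation}

\stmt{Lemma 1} {\it The limit
$h=\lim_{\epsilon\downarrow0}\PP(|D|\le\epsilon)/\epsilon$ exists, and
$\PP(|D|\le t)\le2ht$ for all $t>0$.}

\prf Taking for $F_0$ a path from $a$ to $b$ shows that $D$ is
symmetric. If $\partial F_0=\emptyset$, the reversal preserves $D$, and
maps the event that $F_0$ attains $f(\emptyset)$ onto the convex cone
\[
  \mathcal K=\{J: J(F)\ge0 \text{ whenever } \partial F=\emptyset\}\, .
\]
So conditioning on $\mathcal K$ does not change the law of $D$. On
$\mathcal K$ we have $D=f(\{a,b\})$, which is concave in $J$. Marginals
of log-concave functions are log-concave~\cite{Pre73}, so
$Q(t)=\PP(D>t)$ is log-concave. Since $Q(0)=1/2$ and
$\PP(|D|\le\epsilon)=1-2Q(\epsilon)$, the right derivative of $\log Q$
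at zero is $-h$. Concavity gives
$\PP(|D|\le t)=2Q(-t)-1\le e^{ht}-1$. This proves the claim for
$ht\le1$, and otherwise it is trivial. \done

Now let $G$ be any finite connected graph without loops, with vertex set
$V$. Let the $J_e$ be independent, with densities $\phi_e$ which are
centered Gaussian or two-sided exponential, and put
$\Psi_e(y)=2\int_y^\infty\phi_e$. We define a second problem on $G$.
Independently for each edge $e$, give its two orientations positive
weights $s,s'$ with joint density $-2\phi_e'(s+s')$. Then
\begin{equation}
  \PP(s>y,\ s'>y')=\Psi_e(y+y')\le\Psi_e(y)\Psi_e(y')\, ,
  \label{eq:neg}
\end{equation}
because $\Psi_e$ is log-concave and $\Psi_e(0)=1$. In the exponential
case $s$ and $s'$ are independent exponentials.

We use the contraction algorithm of Chu, Liu and Edmonds~\cite{CLE},
whose behavior with random weights was studied by Ray and
Sen~\cite{RS24}. It is run on a set $\Lambda\subseteq V$. Initially each
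vertex of $\Lambda$ is a {\it cluster}. There are two moves.
\begin{itemize}
\item A maximal cluster $S$ which has not yet done so {\it selects} the
oriented edge of least reduced weight among those leaving $S$. That
reduced weight is called $y_S$. The reduced weight of an edge is its
weight minus the sum of $y_{S'}$ over the smaller clusters $S'$ which
contain its tail.
\item If the edges selected by some maximal clusters join these clusters
in a directed cycle, their union becomes a new cluster.
\end{itemize}
Available moves commute, so the final result does not depend on their
order. The {\it load} of an oriented edge is the sum of $y_S$ over the
clusters which it leaves. The weight of a selected edge equals its load,
and every other weight exceeds its load. We need two standard
facts~\cite{CLE}. If $\Lambda\ne V$, a spanning forest of least weight
directed toward $V\setminus\Lambda$ uses only selected edges. If
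$\Lambda=V$, the algorithm ends with the cluster $V$, for which we set
$y_V=0$, and the least weight of a spanning tree directed toward $x$ is
\begin{equation}
  U(x)=\sum_{S\not\ni x}y_S\, .
  \label{eq:U}
\end{equation}

\stmt{Lemma 2} {\it For any two vertices $a,b$, the variables $D$ and
$U(b)-U(a)$ have the same law.}

\prf Run the algorithm on $V$, and call the list of clusters and
selected edges a {\it scheme}. Each merger is either a {\it link}, in
which two clusters select the two orientations of one edge, or a {\it
ring} of $k\ge2$ clusters joined by $k$ distinct edges. Let $Y_e$ be the
sum of the two loads of $e$. For a fixed scheme, the map from $y$ to the
selected weights is triangular with unit determinant, and the other
weights need only exceed their loads. Reversing a ring changes no load.
If we forget the directions of the rings, the joint density of the
scheme and $y>0$ is therefore
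\begin{equation}
  2^{\#\,\rm rings}\prod_{\rm links}\big[-2\phi_e'(Y_e)\big]
  \prod_{\rm ring\ edges}2\phi_e(Y_e)
  \prod_{\rm other\ edges}\Psi_e(Y_e)\, .
  \label{eq:density}
\end{equation}
We will find the same density in the spin glass.

Put $\ell_e=|J_e|$ and $T=\partial\{e:J_e<0\}\triangle\{a\}$. The set
$T$ is independent of $\ell$, and uniform among the $2^{|V|-1}$ odd
subsets of $V$. Let $g(x)=\min\{\ell(F):\partial F=T\triangle\{x\}\}$.
By Eqn.~\ref{eq:gauge}, $D=g(b)-g(a)$. Independently for each edge, add
an auxiliary variable $R_e$ such that $(\ell_e,R_e)$ has density
$-2\phi_e'(R_e)$ on $0<\ell_e<R_e$.

Fix an undirected scheme and $y>0$. {\it Mark} every link. In each ring
mark a set of edges which leaves an odd number unmarked; there are
$2^{k-1}$ choices. For $e=\{u,v\}$, let $p$ and $q$ be the loads of
$u\to v$ and $v\to u$. Consider those $(\ell,R,T)$ for which
\[
\begin{array}{ll}
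  \ell_e=|p-q|,\ R_e=Y_e & \text{for a link},\\
  \ell_e=|p-q|,\ R_e>Y_e & \text{for a marked ring edge},\\
  \ell_e=Y_e             & \text{for an unmarked ring edge},\\
  \ell_e>Y_e             & \text{for any other edge},
\end{array}
\]
and $T$ is obtained from $V$ by toggling, for each marked edge, the
endpoint with the smaller outgoing load. We check three properties of
this construction.

(i) {\it It gives $g(x)=\sum_{S\not\ni x}y_S+{\rm const}$.} This is the
duality between joins and odd cuts~\cite{EJ73}. Subdivide each marked
edge by a new vertex $m$. Make $\{m\}$ a cluster with
$y_{\{m\}}=(R_e-Y_e)/2$, and give the two halves the lengths
$p+y_{\{m\}}$ and $q+y_{\{m\}}$. Put $m$ into every cluster which
contains $u$ and $v$. Call the new graph $G'$. Each merger now joins an
odd number of pieces, so every cluster of $G'$ has an odd number of
vertices. In particular $|T|$ is odd.

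Let $g'(x)$ be the least length of an edge set of $G'$ which has odd
degree at every vertex except $x$. For $x\in V$ such a set uses exactly
one half of each marked edge, so $g'(x)-g(x)$ is the total length of the
shorter halves. The set must cross every cluster which does not contain
$x$. The length of an edge is at least the sum of $y_S$ over the
clusters which it crosses. Hence, for every vertex of $G'$,
\begin{equation}
  g'(x)\ge\sum_{S\not\ni x}y_S\, .
  \label{eq:dual}
\end{equation}
To attain equality, start at the last merger. In a ring, omit the piece
containing $x$, and join the others in consecutive pairs. In a link,
join $m$ to the piece which does not contain $x$; if $x=m$, use both
halves, noting that $y_{\{m\}}=0$. Repeat inside each piece. In a piece
which does not contain $x$, the endpoint of the edge just used takes the
role of $x$. The length of each edge used equals its sum of $y_S$. A
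cluster with $y_S>0$ is crossed once if it does not contain $x$, and
otherwise not at all. Thus Eqn.~\ref{eq:dual} is an equality.

(ii) {\it The triple $(\ell,R,T)$ determines the scheme, the marks and
$y$.} By (i), $g(v)-g(u)=p-q$. So the marked edges are those with
$\ell_e=|g(u)-g(v)|$, and the triple determines $G'$, its lengths and
$g'$. Give an edge $xx'$ of $G'$ the level
$[g'(x)+g'(x')+{\rm length}]/2$. If $S$ is the smallest cluster
containing both ends, this level is at least
$c(S)=\sum_{S'\not\supseteq S}y_{S'}$, with equality exactly for the
edges of the merger which forms $S$. Passing from a cluster $S$ to the
next larger one increases $c$ by $y_S$. The clusters with more than one
vertex are therefore the nontrivial components formed by the edges of
level at most $t$, as $t$ varies. (Blossoms are recovered in the same
way in Ref.~\cite{CGS12}.) The levels and $c(\{x\})=g'(x)$ then give the
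selected edges and $y$.

(iii) {\it Its density is Eqn.~\ref{eq:density}.} Fix the marks and the
signs of the differences $p-q$. The map from $y$ to the variables
prescribed by equalities is linear and block triangular, with one block
for each merger. For a link the block is $(y_1-y_2,\,y_1+y_2)$, up to a
sign. For a ring its rows are $y_i+y_{i+1}$ for unmarked edges and
$\pm(y_i-y_{i+1})$ for marked ones. Since the number of unmarked edges
is odd, every block has determinant $\pm2$. Integrating out the
remaining variables gives the three products in Eqn.~\ref{eq:density}.
The probability $2^{1-|V|}$ of the prescribed $T$ is the product of
$2^{1-k}$ over the mergers, with $k=2$ for a link. A link thus
contributes a factor $2\cdot2^{-1}=1$. A ring, summed over its markings,
contributes $2\cdot2^{1-k}\cdot2^{k-1}=2$, as required.

By (ii) the events constructed are disjoint. By (iii) their total
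probability is one, and the scheme and $y$ have the same law in the two
problems. The lemma follows from (i) and Eqn.~\ref{eq:U}. \done

For $x\in\Lambda\ne V$, the {\it range} of $x$ in $\Lambda$ is the set
of vertices of $\Lambda$ which can be reached from $x$ along selected
edges. The selected edges make each cluster strongly connected, and the
final maximal clusters form a forest directed out of $\Lambda$. So
exactly one selected edge which leaves $\Lambda$ can be reached from
$x$. We call it the {\it exit} of $x$ from $\Lambda$. It depends only on
the weights of edges which touch $\Lambda$. We will use two consequences
of this definition.
\begin{itemize}
\item[(a)] All vertices in the range of $x$ have the same exit as $x$.
\item[(b)] Let $\Lambda\subset\Lambda'$, and let $x'\in\Lambda$ lie in
the range of $x$ in $\Lambda'$. If the exit of $x'$ from $\Lambda$ also
leaves $\Lambda'$, then it is the exit of $x$ from $\Lambda'$.
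\end{itemize}
Property (b) holds because the algorithm on $\Lambda'$ may begin with
all of the moves for $\Lambda$.

We return to the dual graph of the sample. For a plaquette $v$ in the
bottom row, let $s_v$ and $s'_v$ be the weights of $a\to v$ and
$v\to a$. Let $\mathcal E_v$ be the event that the exit of $v$ from the
set of all plaquettes leads to $b$.

\stmt{Lemma 3} $h\le L\,\EE[s'_v\,1_{\mathcal E_v}]$.

\prf Let $W$ be the least weight of a spanning forest directed toward
$\{a,b\}$. Put $\tau_a=U(b)-W$ and $\tau_b=U(a)-W$. These are positive,
and reflection of the sample exchanges them. Add an edge $ab$ whose bond
$J$ has density $(\lambda/2)e^{-\lambda|J|}$. This replaces $D$ by
$\min(D,J)-\min(0,D+J)$, whose modulus is $\min(|D|,|J|)$. It replaces
$U(b)-U(a)$ by $\min(\tau_a,\xi)-\min(\tau_b,\xi')$, where $\xi,\xi'$
are independent exponentials of rate $\lambda$. With
$M=\min(\tau_b,\xi')$, Lemma 2 for the enlarged graph gives
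\[
  e^{-\lambda t}\,\PP(|D|>t)
  =2e^{-\lambda t}\,\EE\big[e^{-\lambda M}1_{\{\tau_a>t+M\}}\big]\, .
\]
Write $\xi'=\xi_1/\lambda$, with $\xi_1$ of rate one, and let
$\lambda\to\infty$. Then $M\to0$ and $\lambda M\to\xi_1$. Since
$\EE e^{-\xi_1}=1/2$, we find that $|D|$ has the law of $\tau_a$.

Suppose $\tau_a\le\epsilon$, and remove the edge $a\to v$ from the
optimal tree directed toward $b$. Then $s_v\le\epsilon$, and what
remains is a forest of weight at most $W+\epsilon$ which leads $v$ to
$b$. Let $\mathcal E_v(\epsilon)$ be the event that such a forest
exists. It does not involve $s_v$. For $s\le\epsilon$, the density of
$(s_v,s'_v)$ is $2(s+s')\phi(s+s')\le(\epsilon+s')\,2\phi(s')$, and
$2\phi$ is the density of $s'_v$. Hence
\[
  \PP(|D|\le\epsilon)\le
  \epsilon\sum_v\EE\big[(\epsilon+s'_v)1_{\mathcal E_v(\epsilon)}\big]\, .
\]
As $\epsilon\downarrow0$, $\mathcal E_v(\epsilon)$ decreases to the
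event that an optimal forest leads $v$ to $b$. That forest uses only
selected edges, so this event implies $\mathcal E_v$. \done

The bound $\theta\ge-1$ amounts to discarding the indicator in Lemma 3.
To do better, put the same directed weights on $\mathbb{Z}^2$. Fix
$N\ge1$, and let $\Lambda_{i,j}=\{-N,\dots,N\}\times\{i,\dots,j\}$.
Define $u(0)=1$ and
\[
  u(m)=\PP\big((0,1)\text{ exits }\Lambda_{1,m}\text{ through the top}\big)\, .
\]
These numbers are positive, and are nonincreasing by (b). The bounds
below are uniform in $N$.

\stmt{Lemma 4} {\it For $m\ge1$, the probability that $(0,1)$ exits
$\Lambda_{1,m}$ through the top, while $(0,m)$ exits it through the
bottom, is at most $u(m)^2/2$.}

\prf By (a), the two ranges must be disjoint. Fix disjoint sets $A,A'$.
The event that $(0,1)$ has range $A$ and exits through the top is
decided by running the algorithm on $A$ alone. Indeed, on this event the
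maximal clusters of $A$ form a chain which ends outside
$\Lambda_{1,m}$, so they take part in no further merger. The event
occurs precisely when both of the following hold:
\begin{enumerate}
\item it occurs after the edges between $A$ and $A'$ are deleted;
\item each deleted edge, oriented out of $A$, has a weight greater than
the sum of $y_S$ over the clusters containing its tail.
\end{enumerate}
The first condition, and the sums in the second, depend only on edges
which touch $A$ but not $A'$. The same description applies to the event
that $(0,m)$ has range $A'$ and exits through the bottom. Condition on
the weights of all edges except those between $A$ and $A'$, and apply
Eqn.~\ref{eq:neg} to each of the latter. This shows that the joint
probability of the two events is at most the product of their
probabilities.

After summing over $A$ and $A'$, we may therefore realize the two
crossings in independent copies of the weights, and require only that
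the ranges be disjoint. Let $x$ and $x'$ be the abscissas of the two
exits. The ranges contain lattice paths from $(0,1)$ to $(x,m)$ and from
$(0,m)$ to $(x',1)$. By planarity these paths meet unless $xx'<0$. By
mirror symmetry, each crossing occurs with a given sign of its abscissa
with probability at most $u(m)/2$. The total is at most $2[u(m)/2]^2$.
\done

\stmt{Lemma 5} {\it For all $n\ge1$,}
\begin{equation}
  \sum_{l=1}^n u(l)\,u(n+1-l)\le2+\frac12\sum_{l=1}^n u(l)^2\, .
  \label{eq:conv}
\end{equation}

\prf Let $A_l$ be the event that $(0,l)$ exits $\Lambda_{1,l}$ through
the bottom. For $l\ge k+2$, let $B_{k,l}$ be the event that $(0,k+2)$
exits $\Lambda_{k+2,l}$ through the top, and let $B_{k,k+1}$ be the sure
event. Then $\PP(A_l)=u(l)$ and $\PP(B_{k,l})=u(l-k-1)$. By (b),
$B_{k,l}$ decreases with $l$. Define recursively
\[
  Z_l=A_l\setminus\bigcup_{1\le k<l}(Z_k\cap B_{k,l})\, ,\qquad
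  z_l=\PP(Z_l)\, .
\]
In words, we scan the rows upward. When we find a downward crossing we
start an upward one above it, and we ignore further downward crossings
for as long as the upward one survives. The event $Z_k$ depends only on
edges which touch rows $1,\dots,k$. It is therefore independent of all
exits from $\Lambda_{k+2,l}$.

The events $Z_k\cap B_{k,n+1}$, $1\le k\le n$, are disjoint, because for
$k<l\le n$ the event $Z_k\cap B_{k,n+1}$ excludes $Z_l$. Thus, for every
$n$,
\begin{equation}
  \sum_{k=1}^n z_k\,u(n-k)\le1\, .
  \label{eq:one}
\end{equation}
If $A_l$ occurs and $Z_l$ does not, then $Z_k\cap B_{k,l}$ occurs for
some $k<l$. When $l\ge k+2$, property (b) shows that $(0,l)$ also exits
$\Lambda_{k+2,l}$ through the bottom. Lemma 4 now gives
\begin{equation}
  u(l)\le z_l+\sum_{k=1}^{l-1}z_k\,\pi(l-k-1)\, ,
  \label{eq:two}
\end{equation}
where $\pi(0)=1$ and $\pi(m)=u(m)^2/2$ for $m\ge1$. Multiply
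Eqn.~\ref{eq:two} by $u(n-l)$, sum over $l\le n$, and use
Eqn.~\ref{eq:one} for each fixed value of $m=l-k-1$. The result is
\[
  \sum_{l=1}^n u(l)\,u(n-l)\le1+\sum_{m=0}^{n-2}\pi(m)\, .
\]
Since $u$ is nonincreasing, Eqn.~\ref{eq:conv} follows. \done

If $u(n)$ were proportional to $n^{-\delta}$ with $\delta<1/2$,
Eqn.~\ref{eq:conv} would require $\kappa(\delta)\le1/2$. The next lemma
reaches the same exponent without assuming a power law.

\stmt{Lemma 6} {\it For $0<\delta<\delta_0$ and all $n\ge1$,
$u(n)^2\le2n^{-2\delta}/[\kappa(\delta)-1/2]$.}

\prf Put $\gamma=1-2\delta$ and $\Sigma_j=\sum_{l=1}^ju(l)^2$. Given
$n_0$, let $\mu$ be the maximum of $\Sigma_j/j^\gamma$ over $j\le n_0$,
and let it be attained at $j=n$. Define $\omega_l>0$ and $\rho_l$ by
\[
  \omega_l^2=l^\gamma-(l-1)^\gamma\, ,\qquad
  \rho_l=\frac{u(n+1-l)}{u(l)}\, ,\qquad 1\le l\le n\, .
\]
The partial sums of $\mu\omega_l^2-u(l)^2$ are nonnegative, and the last
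one is zero. The sequence $\rho_l$ is nondecreasing. Summation by parts
therefore gives
\[
  \sum_l u(l)\,u(n+1-l)=\sum_l\rho_l\,u(l)^2\ge\mu\sum_l\rho_l\,\omega_l^2\, .
\]
Since $\rho_l\rho_{n+1-l}=1$, pairing $l$ with $n+1-l$ shows that the
last sum is at least $\sum_l\omega_l\omega_{n+1-l}$. Applying the
Cauchy--Schwarz inequality on each interval $[l-1,l]$, we obtain
\[
  \sum_l\omega_l\,\omega_{n+1-l}\ge
  \gamma\int_0^n[x(n-x)]^{-\delta}\,dx=\kappa(\delta)\,n^\gamma\, .
\]
Eqn.~\ref{eq:conv} now yields
$\kappa(\delta)\mu n^\gamma\le2+\mu n^\gamma/2$, so
$\mu\le2/[\kappa(\delta)-1/2]$. Finally,
$n_0u(n_0)^2\le\Sigma_{n_0}\le\mu n_0^\gamma$. \done

\noindent{\it Proof of the Theorem.} We must still control sideways
escape, since the sample is a cylinder. Let
$\Pi_r=\{-r,\dots,r\}\times\{1,\dots,r\}$, and let $w(r)$ be the
probability that $(0,1)$ does not exit $\Pi_r$ through the bottom. By
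(b), $w$ is nonincreasing.

Call an $r\times r$ square {\it open} if it contains a path from its
left column to its right column, all of whose vertices exit the square
through the left or right side. This event is incompatible with its
rotation by $90^\circ$, since the two paths would share a vertex. So a
square is open with probability at most $1/2$. Take the three squares in
rows $1,\dots,r$ whose left columns are $r+2$, $2r+3$ and $3r+4$,
together with their mirror images. No edge touches two of these squares,
or one of them and $\Pi_r$.

Set $N=7r$, and suppose that $(0,1)$ does not exit $\Pi_{7r}$ through
the bottom. By (b), it exits $\Lambda_{1,r}$ through the top or through
a side. In the second case its range crosses the three squares on that
side, and by (b) all three are open. Also by (b), $(0,1)$ does not exit
$\Pi_r$ through the bottom. By independence,
\[
  w(7r)\le u(r)+2\cdot2^{-3}\,w(r)\, .
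\]
Since $7^\delta<4$, Lemma 6 implies that $r^\delta w(r)$ is bounded, for
every $\delta<\delta_0$.

For $r=\lfloor L/2\rfloor-1$, a copy of $\Pi_r$ based at $v$ fits in the
dual graph of the sample. Property (b) gives
$\PP(\mathcal E_v)\le w(r)$. All moments of $s'_v$ are finite, and
$\delta<\delta_0$ is arbitrary. Lemma 3 and H\"older's inequality
therefore give $h\le CL^{1-\delta}$ for every such $\delta$. With Lemma
1 and $\Delta E_L=2D$, this is Eqn.~\ref{eq:main}. \done

At $\delta=0.395$, the first five factors in Eqn.~\ref{eq:kappa} have a
product greater than $0.5164$. The product of the others is at least
$1-\delta^2/(5.5-\delta)>0.9694$. Hence $\kappa(0.395)>1/2$, and
$\delta_0>0.395$. Taking $t=L^{\delta-1}/(2C)$ in Eqn.~\ref{eq:main}, we
conclude that $\EE|\Delta E_L|\ge cL^{-0.605}$, and so
\begin{equation}
  \theta\equiv\liminf_{L\to\infty}\frac{\log\EE|\Delta E_L|}{\log L}
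  \ \ge\ \delta_0-1\ >\ -0.605\, .
  \label{eq:theta}
\end{equation}
The median of $|\Delta E_L|$ obeys the same bound.
Eqn.~\ref{eq:theta} does not determine $\theta$, and it is consistent
with both the measured value~\cite{KW18} and the conjectured
one~\cite{Fis07}. It does exclude $\theta=-3/4$, the value which
Eqn.~\ref{eq:AHHM} assigns to walls with the dimension $4/3$ of a
self-avoiding walk.

For $\theta<0$, scaling theory identifies the thermal exponent as
$\nu=-1/\theta$. If one accepts this identification, which is not part
of the theorem, then
\begin{equation}
  \nu\ge\frac{1}{1-\delta_0}>1.65\, .
\end{equation}

\end{document}
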